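\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\dense}{\mathsf{Dense}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}

\title{Approximation Schemes for Orienteering and $k$-MST\\ in Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider routing problems in which the vertices to be visited must also be chosen, on edge-weighted graphs that exclude a fixed minor. In {\em orienteering}, vertices carry prizes, and one seeks an $s$--$t$ walk of maximum prize within a length budget. We give a randomized polynomial time approximation scheme that never exceeds the budget. To our knowledge no such scheme was known even for planar graphs. The same algorithm gives polynomial time approximation schemes for $k$-MST and $k$-stroll in minor-free graphs, where the known schemes take quasi-polynomial time.

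The proof places depots on the unknown optimal route and pays for cutting the route by connections to these depots, which resembles the location-routing analysis of G{\o}rtz and Nagarajan. The resulting error is proportional to the length of the dense part of the route, and not to its total length. This is what allows a hard budget.
\end{abstract}

\section{Introduction}

In problems such as TSP and Steiner tree, the vertices to be served are part of the input. On planar graphs such problems are handled by computing a subgraph of weight $O(\mathsf{Opt})$ that contains a near-optimal solution, see e.g.~\cite{BKM09,BCEHKM11}. Much less is known when a quota or a budget determines how many vertices are served. The optimum may then occupy a tiny and unknown part of the graph, and it is not clear where to look for such a subgraph.

Formally, we are given a connected undirected graph $G=(V,E)$ with nonnegative integer edge lengths, its shortest path metric $d$, and vertices $s,t$ (possibly equal). Each vertex $v$ has a prize $\pi(v)\ge0$. For a walk or tree $T$, let $d(T)$ be its length and $\pi(T)$ the total prize of its distinct vertices. The {\em orienteering} problem asks for an $s$--$t$ walk that maximizes $\pi(T)$ subject to $d(T)\le\beta$, for a given budget $\beta\ge d(s,t)$. The {\em $k$-stroll} problem asks for a shortest $s$--$t$ walk through at least $k$ distinct vertices; the case $s=t$ is $k$-TSP. The {\em $k$-MST} problem asks for a shortest tree on at least $k$ vertices.

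All three problems have a polynomial time approximation scheme (PTAS) in the Euclidean plane~\cite{A98,M99,CH08,GKR22}. This paper shows that the same holds in every proper minor-closed class of graphs.

\subsection{Our Results}

Throughout, $h\ge4$ and $\epsilon>0$ are constants. The algorithms always return a feasible solution, and achieve the stated ratio with probability at least $1/2$. The exponent of the running time depends on $h$ and $\epsilon$.

\begin{theorem}\label{th:orient}
Orienteering in $K_h$-minor-free graphs has a randomized polynomial time $(1-\epsilon)$-approximation algorithm.
\end{theorem}

\begin{theorem}\label{th:kmst}
The $k$-MST and $k$-stroll problems in $K_h$-minor-free graphs have randomized polynomial time $(1+\epsilon)$-approximation algorithms.
\end{theorem}

Theorem~\ref{th:kmst} does not by itself give Theorem~\ref{th:orient}. When $d(s,t)$ is close to $\beta$, a walk of length $(1+\epsilon)\beta$ may collect all of its prize at vertices that no feasible walk reaches. In Section~\ref{sec:redn} we reduce both results to one statement with a finer error term, Theorem~\ref{th:main}.

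Our analysis resembles the way G{\o}rtz and Nagarajan~\cite{GN11} locate depots for capacitated vehicle routing. Splitting a tree into loads of size $Q$ and joining the pieces to depots $S$ costs about $\frac1Q\sum_u q_u\,d(u,S)$, where $q_u$ is the demand at $u$; this bound goes back to~\cite{HK85}. They choose $S$ so that this median term and a spanning tree term are small simultaneously. A random partition at scale $\Delta$ also splits a route, about once per $\Delta$ units of length. So we treat length as demand and $\Delta$ as capacity, and locate depots for the loose ends. Depots must themselves be connected, so each depot becomes a demand at larger scales. We open one only where it collects much more demand than it creates, which keeps both terms small at all scales at once. Our depots appear only in the analysis and are placed by a greedy rule, whereas~\cite{GN11} uses local search.

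Section~\ref{sec:part} constructs the random partitions. Section~\ref{sec:dp} gives the algorithm, a dynamic program in which every cell of a hierarchical partition chooses its own subdivision. The main work is in Section~\ref{sec:reroute}. There we show that the sparse part of the route can be followed with no error, and that all detours can be charged to demand collected by depots.

\subsection{Related Work}

In general metrics, Blum et al.~\cite{BCKLMM07} gave the first constant factor for orienteering, introduced the {\em excess} of a path, and proved APX-hardness. The factor was improved to $3$ in~\cite{BBCM04} and to $2+\epsilon$ in~\cite{CKP12}. We know of no better earlier ratio specific to planar graphs. Chen and Har-Peled~\cite{CH08} gave a PTAS in Euclidean spaces of fixed dimension; the segment argument in our proof of Theorem~\ref{th:orient} is theirs. Ren and Salavatipour~\cite{RS24} treat graphs of bounded treewidth, and doubling metrics in quasi-polynomial time.

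For $k$-MST, Garg~\cite{G05} gave a $2$-approximation in general graphs. Quasi-polynomial schemes for minor-free graphs follow from work of Cohen-Addad~\cite{C22} and from embeddings into polylogarithmic treewidth~\cite{CLPP23}. Recently Le~\cite{L26} embedded planar graphs into treewidth $O(\log n/\epsilon)$. Combined with single-exponential dynamic programs~\cite{BCKN15}, such an embedding handles planar $k$-MST and $k$-stroll, so we claim Theorem~\ref{th:kmst} as new only beyond planar graphs. These embeddings stretch distances by a factor $1+\epsilon$, and so do not preserve the budget in orienteering.

Portals and patching are due to Arora~\cite{A98}. Bartal, Gottlieb and Krauthgamer~\cite{BGK16} separated dense from sparse parts of a tour in doubling metrics, and let a dynamic program choose among several random partitions. We use both of these ideas. Section~\ref{sec:part} combines known techniques: shortcut partitions~\cite{CCLMST24}, sparse covers from weak coloring orders~\cite{GKS17,BP24}, random partitions from sparse covers~\cite{CF25}, and random deletions that preserve short witness paths~\cite{DL21}.

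\section{Reducing orienteering to routing with depots}\label{sec:redn}

We first normalize $G$. Contract the edges of length zero, adding up prizes, delete loops, and multiply all lengths and the budget by $4$. Bisect every edge, and keep bisecting its two end pieces while they are longer than $2$. New vertices get prize zero. The result is a simple $K_h$-minor-free graph of polynomial size; let $n=|V|$. Every edge is longer than $1$, and edges with a common end differ in length by a factor of at most $2$. Hence every edge is a shortest path, and
\begin{equation}\label{eq:norm}
d(e)\le 2\,d(u,v)\qquad\mbox{whenever $u$ is an end of edge $e$ and $v\ne u$.}
\end{equation}

A {\em route} is an $s$--$t$ walk, or a tree containing $s$; for trees we set $t=s$. We view a route $T$ as a connected multiset of edges of $G$.

\paragraph{Locating depots.} Fix a route $T$ and an integer $q\ge8$. We build a laminar family of {\em groups} of edges of $T$. A group $y$ has a vertex set $V(y)$, consisting of the ends of its edges, a {\em depot} $z(y)\in V(y)$, and a {\em load} $\ell(y)$. Initially each edge $e$ forms an open {\em simple} group, with load $d(e)$ and either end as its depot. For $\rho=1,2,4,\ldots$ in turn, repeat the following step as long as it applies.
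\begin{quote}
Find $x\in V$ such that the open groups $y$ with $\ell(y)\le\rho$ and $d(x,z(y))\le\rho$ have total load at least $q\rho$. Close these groups and set $\sigma(y)=\rho$ for each of them. Their union becomes a new open {\em compound} group, with load $4\rho$ and any of its vertices as depot.
\end{quote}
Each step reduces the number of open groups, so there are finitely many steps. Groups that are never closed have $\sigma(y)=\infty$. Define $\dense_q(T)$ as the total length of the edges whose simple group is closed.

\begin{lemma}\label{lem:depots}
The groups have the following properties.
\begin{enumerate}
\item[(a)] $V(y)$ has diameter at most $\ell(y)$. If a set of groups covers the edges of a $u$--$v$ walk, then its total load is at least $d(u,v)$.
\item[(b)] For every $x\in V$ and every integer power of two $\rho$, the groups with $\ell(y)\le\rho<\sigma(y)$ and $d(x,z(y))\le\rho$ have total load less than $q\rho$.
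\item[(c)] The closed groups have total load at most $2\,\dense_q(T)$. The compound groups have total load at most $\frac8q\,\dense_q(T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vertices of a new compound group are within $2\rho$ of $x$, which gives the diameter bound. A shortest chain of intersecting sets $V(y)$ from $u$ to $v$ uses each group at most once, which gives the rest of (a).

Part (b) is vacuous for $\rho<1$. Otherwise the groups in question are created before stage $\rho$ and are still open when that stage ends, so (b) is the stopping condition.

For (c), let $M$ be the total load of the closed groups. The compound groups have total load at most $4M/q$. So $M\le\dense_q(T)+4M/q$, and both bounds follow from $q\ge 8$.
\end{proof}

The {\em excess} of a walk is its length minus the distance between its ends.

\begin{lemma}\label{lem:excess}
If $T$ is a concatenation of $\mu$ walks of total excess $X$, then $\dense_{16\mu}(T)\le2X$.
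\end{lemma}
\begin{proof}
Let $q=16\mu$, and cover each of the $\mu$ walks by groups that are never closed. A simple group is used by one walk and a compound group by at most $\mu$ walks. By Lemma~\ref{lem:depots}(a) and (c),
$$d(T)-X\le d(T)-\dense_q(T)+\mu\cdot\tfrac8q\,\dense_q(T)=d(T)-\tfrac12\,\dense_q(T).$$
\end{proof}

The remaining sections prove the following.

\begin{theorem}\label{th:main}
Fix $h$, $q\ge8$ and $\delta>0$. Given a normalized $K_h$-minor-free graph with integer prizes and vertices $s,t$, a randomized algorithm outputs a list of routes in time polynomial in the input size and $\pi(V)$, with the following guarantee. For each route $T$, with probability at least $1/2$ the list contains a route of the same kind (walk or tree) with prize at least $\pi(T)$ and length at most $d(T)+\delta\cdot\dense_q(T)$.
\end{theorem}

Theorem~\ref{th:kmst} follows because $\dense_q(T)\le d(T)$. We give unit prizes to the original vertices, take $q=8$ and $\delta=\epsilon$, and for $k$-MST try every $s$.

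\begin{proof}[Proof of Theorem~\ref{th:orient}]
Let $\mu=\lceil2/\epsilon\rceil$. Guess the largest prize $\pi^*$ on an optimal walk; we may assume $\pi^*>0$. Set larger prizes to zero and round the others down to multiples of $\pi^*/(\mu n)$. This loses at most a $1/\mu$ fraction of the optimum, so we may assume that the prizes are polynomially bounded integers.

Let $T^*$ be an optimal walk. For $i=1,\ldots,\mu-1$, break $T^*$ at the first position where the collected prize reaches $i\,\pi(T^*)/\mu$. This gives $\mu$ segments, some possibly trivial. The vertices first visited in the interior of any one segment have prize at most $\pi(T^*)/\mu$. Let $X$ be the largest excess of a segment, and obtain $T$ by replacing that segment with a shortest path. Then $d(T)\le\beta-X$ and $\pi(T)\ge(1-1/\mu)\,\pi(T^*)$. By Lemma~\ref{lem:excess}, $\dense_{16\mu}(T)\le2\mu X$.

Apply Theorem~\ref{th:main} with $q=16\mu$ and $\delta=1/(2\mu)$. With probability at least $1/2$ the list contains a walk of length at most $\beta$ and prize at least $\pi(T)$. We return the best feasible walk among those listed and a shortest $s$--$t$ path. The ratio is $(1-1/\mu)^2\ge1-\epsilon$.
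\end{proof}

\section{Random partitions for minor-free graphs}\label{sec:part}

The excluded minor is used only through the three known results below. A {\em cluster} is a part of a vertex partition $\cP$, and $G/\cP$ is the unweighted graph obtained by contracting the clusters.

\begin{theorem}[\cite{CCLMST24}]\label{th:shortcut}
There is an integer $\kappa=\kappa(h)$ such that, given an edge-weighted $K_h$-minor-free graph $G$ and $\Delta>0$, one can compute in polynomial time a partition $\cP$ with the following properties. Each cluster induces a connected subgraph of diameter at most $\Delta$. Any two vertices at distance at most $2\Delta$ lie in clusters at most $\kappa$ hops apart in $G/\cP$.
\end{theorem}

Given a linear order on the vertices of an unweighted graph, let $W_r(X)$ be the set of vertices $P$ for which some $X$--$P$ path with at most $r$ edges has $P$ as its least vertex.

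\begin{theorem}[\cite{HOQRS17}, see also~\cite{BP24}]\label{th:wcol}
Given a $K_h$-minor-free graph and $r$, one can compute in polynomial time an order in which every $|W_r(X)|$ is bounded by a function of $h$ and $r$.
\end{theorem}

\begin{theorem}[\cite{DHK05}]\label{th:delete}
Given a $K_h$-minor-free graph and $p\ge2$, one can partition its vertices in polynomial time into $p$ classes, so that deleting any one class leaves treewidth $O_h(p)$.
\end{theorem}

\begin{lemma}\label{lem:part}
There is a power of two $c=c(h)\ge2$ with the following property. Given $\Delta>0$, one can compute in polynomial time a partition $\cP$ of $V$ into clusters of diameter at most $\Delta$, centers $z_P\in P$, a graph $Q$ on $\cP$, and for any $\theta\in[0,\Delta)$ a map $f_\theta:V\to\cP$, such that:
\begin{enumerate}
\item[(P1)] Every $v$ is within $c\Delta$ of the center of $f_\theta(v)$.
\item[(P2)] Let $A\subseteq V$ have diameter $\rho$. For uniform $\theta$, the map $f_\theta$ is non-constant on $A$ with probability at most $c\rho/\Delta$. If $\rho\le\Delta$ then $|f_\theta(A)|\le c$ for all $\theta$.
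\item[(P3)] For each edge $uv$ of $G$, the clusters $f_\theta(u)$ and $f_\theta(v)$ are equal or adjacent in $Q$.
\item[(P4)] Clusters whose centers are at distance $\lambda$ are joined by a path in $Q$ with at most $c(1+\lambda/\Delta)$ edges, whose sequence of centers has length at most $c(\Delta+\lambda)$.
\item[(P5)] For any constant $\eta\in(0,1)$ one can sample in polynomial time a spanning subgraph $Q'$ of $Q$, of treewidth $O_h(1/\eta)$, that omits each edge with probability at most $\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G_0$ be $G$ without the edges longer than $2\Delta$. Obtain $\cP$ by applying Theorem~\ref{th:shortcut} to the components of $G_0$, and choose the centers arbitrarily. Write $[v]$ for the cluster of $v$. The graphs $H=G_0/\cP$ and $H^+=G/\cP$ are $K_h$-minor-free. Clusters adjacent in $H$ have centers within $4\Delta$. Order $H$ by Theorem~\ref{th:wcol} with $r=3\kappa$, and define
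$$C_P=\{v: P\in W_{2\kappa}([v])\},\qquad g_P(v)=d(v,V\setminus C_P),$$
where $d(v,\emptyset)=\infty$. Let $f_\theta(v)$ be the least $P$ with $g_P(v)>\theta$.

Let $P_v$ be the least cluster within $\kappa$ hops of $[v]$ in $H$. If $d(u,v)\le2\Delta$, then shortest paths in $H$ from $[u]$ to $[v]$ and from $[v]$ to $P_v$ stay within $\kappa$ hops of $[v]$, so $u\in C_{P_v}$. Therefore $g_{P_v}(u)>\Delta$ whenever $d(u,v)\le\Delta$. In particular $f_\theta$ is well defined. Also $f_\theta(v)\in W_{2\kappa}([v])$, which gives (P1).

For (P2) we may assume $\rho\le\Delta$. Fix $v\in A$, and let $P=f_\theta(u)$ for some $u\in A$. Then $P\in W_{2\kappa}([u])$ and $P$ is no later than $P_v$ in the order, so $P\in W_{3\kappa}([v])$. This set has bounded size and does not depend on $\theta$. If $f_\theta$ is non-constant on $A$, then its least value $P$ on $A$ satisfies $\min_A g_P\le\theta<\max_A g_P$. As $g_P$ is $1$-Lipschitz, this has probability at most $\rho/\Delta$ for each $P$.

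Join distinct $P,P'$ in $Q$ if $P\in W_{2\kappa}(X)$ and $P'\in W_{2\kappa}(X')$ for some $X,X'$ that are equal or adjacent in $H^+$. Then (P3) holds, and $H^+\subseteq Q$. For (P4), greedily split a shortest path between the two centers into at most $1+\lambda/\Delta$ pieces, each a single edge or a subpath of length at most $2\Delta$. Replace an edge by at most one hop in $H^+$, and a short subpath by at most $\kappa$ hops in $H$.

For (P5), apply Theorem~\ref{th:delete} to $H^+$ with $p=\lceil(4\kappa+2)/\eta\rceil$, and let $Z$ be a uniformly random class. For each edge $PP'$ of $Q$, fix witnessing paths from $X$ to $P$ and from $X'$ to $P'$. They contain at most $4\kappa+2$ clusters. Keep the edge in $Q'$ if both paths avoid $Z$.

It remains to bound the treewidth. For $P\notin Z$, let $J_P$ be the set of clusters $X$ for which $P\in W_{2\kappa}(X)$ has a witnessing path in $H-Z$. Each $J_P$ is connected in $H-Z$, and each $X$ lies in boundedly many of these sets. In a tree decomposition of $H^+-Z$, replace each $X$ by $\{P:X\in J_P\}$. The result is a tree decomposition of $Q'-Z$ of width $O_h(p)$. The clusters of $Z$ are isolated in $Q'$.
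\end{proof}

\section{The dynamic program}\label{sec:dp}

From now on $O(\cdot)$ hides constants that depend only on $h$. Let $\gamma\le1/(16c^2)$ be a power of $1/2$ that is a sufficiently small multiple of $\delta$. Let $R=2^r$, where the integer $r$ is chosen so that
\begin{equation}\label{eq:R}
R\ge96c^2q^2\qquad\mbox{and}\qquad r\ge\gamma^{-1}\log_2(16c/\gamma).
\end{equation}
In particular $R\ge1/\gamma$.

\paragraph{Sampling.} Choose $\xi\in\{0,\ldots,r-1\}$ uniformly, and set $\Delta_j=2^{rj-\xi}/c$ for all integers $j$. Let $L$ be the least positive integer such that $\Delta_L$ is at least the diameter of $G$. Thus $L$ is polynomial in the input size. Let $\Lambda=\lceil\log_2(8nL)\rceil$.

For each {\em level} $0\le j<L$, apply Lemma~\ref{lem:part} with $\Delta=\Delta_j$ to get $\cP_j$ and $Q_j$, and sample $Q'_j$ with $\eta=\gamma/R$. Also sample maps $f_{j,1},\ldots,f_{j,5\Lambda}$, each with its own uniform $\theta$. All samples are independent given $\xi$. (Distances are dyadic rationals, so polynomially many bits of $\theta$ determine $f_\theta$.) Compute a rooted binary tree decomposition $\cT_j$ of $Q'_j$, of width at most a constant $\tau$~\cite{B96}. By adding nodes, give each $P\in\cP_j$ a {\em private leaf} whose bag contains $P$.

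\paragraph{Regions.} Let $\cF_L=\{V\}$. For $i<L$, let $I_i=\{j:i\le j<\min(i+\Lambda,L)\}$, and let $\cF_i$ consist of the sets
\begin{equation}\label{eq:window}
\{u\in V: f_{j,a_j}(u)=f_{j,a_j}(v)\mbox{ for all }j\in I_i\},
\end{equation}
where $v\in V$ and the $a_j$ are positive integers with $\sum_{j\in I_i}a_j\le5\Lambda$. There are at most $2^{5\Lambda}$ such sequences, so $\cF_i$ has polynomial size.

For a node $g$ of $\cT_j$, let $\cP_j(g)$ be the set of clusters whose private leaf is in the subtree of $g$. The family $\cU$ of {\em regions} consists of $\emptyset$ and all sets $U\cap f_{j,a}^{-1}(\cP_j(g))$ with $0\le j<L$, $U\in\cF_{j+1}$, $a\le5\Lambda$ and $g\in\cT_j$. It has polynomial size and contains $V$.

\paragraph{The table.} Let $K$ be a constant, fixed in Section~\ref{sec:reroute}. A {\em state} $(U,B,\cC,O,k)$ consists of a region $U$, a set $B\subseteq V$ with $|B|\le K$, a partition $\cC$ of $B$, a set $O\subseteq B$, and an integer $0\le k\le\pi(V)$. States are derived by four rules.
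\begin{itemize}
\item {\em Start.} Derive $(U,B,\mbox{singletons},\emptyset,\pi(U\cap B))$ at cost zero.
\item {\em Link.} For distinct $x,x'\in B$, unite their classes, replace $O$ by $O\triangle\{x,x'\}$, and pay $d(x,x')$.
\item {\em Merge.} Combine two states whose regions are disjoint subsets of $U$ into a state with region $U$. Take the union of the sets $B$, the join of the partitions, the symmetric difference of the sets $O$, and the sums of the values $k$ and of the costs.
\item {\em Forget.} Remove from $B$ a vertex that is not in $O$ and is not alone in its class.
\end{itemize}
A cheapest derivation need not repeat a state along a branch. So cheapest derivations of all states are found by polynomially many rounds of updates.

Let $F$ be the multiset of pairs linked in a derivation, and consider the multigraph $(V(F)\cup B,F)$. By induction, its set of odd-degree vertices is $O$, each component meets $B$, each class of $\cC$ lies in one component, and its vertices in $U$ have prize at least $k$. Note that $F$ may leave $U$. Regions serve only to ensure that no prize is counted twice.

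For each $k$, take a cheapest derivation (if any) of the state with $U=V$, $B=\{s,t\}$, a single class, and $O=\{s\}\triangle\{t\}$. Replace the pairs of $F$ by shortest paths and output an Euler trail from $s$ to $t$. For trees, run the same program without $O$ and output a spanning tree of the result.

\begin{lemma}\label{lem:dp}
Let $T$ be a route. Let $T'$ be a connected multigraph whose nodes have locations in $V$, with edge lengths given by $d$. Let $s',t'$ be nodes located at $s,t$, and if $T$ is a walk, assume that the set of odd-degree nodes is $\{s'\}\triangle\{t'\}$. Suppose $T'$ has a rooted binary tree decomposition, with a region attached to each bag, such that:
\begin{enumerate}
\item[(i)] every bag has at most $K$ nodes and contains $s'$ and $t'$;
\item[(ii)] the root has region $V$, and the regions of the children of a bag are disjoint subsets of its region;
\item[(iii)] for each $v\in V(T)$, some leaf has region $\{v\}$ and contains a node located at $v$.
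\end{enumerate}
Then the algorithm outputs a route of the same kind as $T$, with prize at least $\pi(T)$ and length at most $d(T')$.
\end{lemma}
\begin{proof}
Assign each edge of $T'$ to one bag containing its ends. We derive a state for each bag from the leaves up, in which $U$ is the region of the bag and $B$ is its set of locations. At a leaf, use Start. At any other bag, first forget in the children's states the locations that do not occur in this bag. Then merge these states with each other and with a Start state that has region $\emptyset$ and set $B$. In both cases, link the edges assigned to the bag, skipping those whose ends have the same location. Two nodes of a bag that are connected by edges assigned in its subtree then have locations in the same class.

We check that forgetting a location $x$ is allowed. A node at $x$ that occurs in the child's subtree is not in the parent bag, so all its edges have been linked. In the case of walks its degree is even, and hence $x\notin O$. Next, follow a path in $T'$ from a node at $x$ in the child's bag towards $s'$, until it first meets the parent bag. This subpath uses only linked edges, and its last node is in both bags. So the class of $x$ contains a location that is kept.

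At the root, forget everything except $s$ and $t$ in the same way. The derivation costs $d(T')$, and $k\ge\pi(T)$ by (iii).
\end{proof}

\section{Rerouting through depots}\label{sec:reroute}

Fix a route $T$, which we may assume has an edge, and its groups from Section~\ref{sec:redn}. We will construct a multigraph $T'$ as in Lemma~\ref{lem:dp}.

For an edge $e$ of $T$ and $j\ge0$, let $y_j(e)$ be the smallest group that contains $e$ and has $\sigma>\gamma\Delta_j$. Let $Y_j=\{y_j(e):e\in T\}$. The group $y_0(e)$ is simple, and $y_{j+1}(e)$ is determined by $y_j(e)$. By minimality,
\begin{equation}\label{eq:small}
\ell(y)\le4\gamma\Delta_j\qquad\mbox{for every compound group }y\in Y_j.
\end{equation}
Call $y\in Y_j$ {\em $j$-stable} if $\sigma(y)>\Delta_{j+2}$. Stable groups will cross the partition at level $j$ at no extra cost. The other groups will make detours, which is affordable because a group is unstable at only three levels.

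\subsection{Choosing the cells}

For the analysis, extend the samples $f_{j,1},f_{j,2},\ldots$ to infinite independent sequences. We define a tree of {\em cells} from the top. The only cell of level $L$ is $V$, with an arbitrary center. A nonempty cell $U$ of level $j+1\ge1$ picks an index $a(U)$ as described below. It has one child for every $P\in\cP_j$, with vertex set $U\cap f_{j,a(U)}^{-1}(P)$ and center $z_P$. Empty children are retained, but have no children of their own.

By (P1), a cell of level $j$ lies within $c\Delta_j$ of its center and has diameter at most $2c\Delta_j$. Since $c\Delta_0\le1$, a nonempty cell of level $0$ is a single vertex, which is its center.

Let $U$ have level $j+1$. A group $y$ is {\em pinned at $U$} if it is $j$-stable and $V(y)$ meets at least two children of $U$. For a cell $D$ of level $i$, let $\Pi(D)$ be the set of groups of load at most $\Delta_{i+1}$ that meet $D$ and are pinned at a proper ancestor of $D$. Put $b_0=4cqR^2$. We let $a(U)$ be the least index for which both of the following hold.
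\begin{enumerate}
\item[(G1)] At most $b_0$ groups are pinned at $U$.
\item[(G2)] There are no $y$ pinned at $U$ and $y'\in\Pi(U)$ with $\ell(y)\le\Delta_{j-3}$ and $d(z(y),z(y'))\le\Delta_{j-3}$.
\end{enumerate}

\begin{claim}\label{cl:pins}
If the proper ancestors of $D$ satisfy (G1) and (G2), then $|\Pi(D)|\le6b_0$.
\end{claim}
\begin{proof}
Let $D$ have level $i$. Its five nearest ancestors contribute at most $5b_0$ groups. We show that at most one other ancestor contributes. Otherwise some $y\in\Pi(D)$ is pinned at an ancestor $U$ of level $j+1$ with $j\ge i+5$, and some $y'\in\Pi(D)$ is pinned above $U$. Then $y'\in\Pi(U)$ and $\ell(y)\le\Delta_{i+1}$. Moreover
$$d(z(y),z(y'))\le2\Delta_{i+1}+2c\Delta_i\le\Delta_{i+2}\le\Delta_{j-3},$$
contradicting (G2).
\end{proof}

\begin{claim}\label{cl:good}
Condition on $\xi$ and on the maps of levels above $j$. For each nonempty cell $U$ of level $j+1$, a random map satisfies (G1) and (G2) with probability at least $1/2$.
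\end{claim}
\begin{proof}
Consider the $j$-stable groups with at least two vertices in $U$. By~\eqref{eq:small} and the diameter of $U$, their loads are at most $\Delta_{j+2}$ and their depots are within $\Delta_{j+2}$ of a fixed vertex of $U$. Their total load is less than $q\Delta_{j+2}$ by Lemma~\ref{lem:depots}(b). By (P2), at most $cqR^2$ of them are pinned in expectation. So (G1) fails with probability at most $1/4$.

For each $y'\in\Pi(U)$, the $j$-stable groups that could violate (G2) with $y'$ have total load less than $q\Delta_{j-3}$, again by Lemma~\ref{lem:depots}(b). By (P2) and Claim~\ref{cl:pins}, (G2) fails with probability at most $6b_0\cdot cqR^{-3}=24c^2q^2/R\le1/4$.
\end{proof}

Under the same conditioning, the map chosen by $U$ is distributed as a random map conditioned on (G1) and (G2). So it obeys the probability bound in (P2) with $2c$ in place of $c$. Next we show that the algorithm's polynomial family of regions captures these choices.

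\begin{lemma}\label{lem:family}
With probability at least $3/4$, all indices $a(U)$ are at most $5\Lambda$, and every nonempty cell of every level $i$ belongs to $\cF_i$.
\end{lemma}
\begin{proof}
Fix $\xi$, a vertex $v$ and a level $i<L$. Let $a_j$ be the index picked by the cell of level $j+1$ that contains $v$. Given the higher levels, $a_j$ is geometric with success probability at least $1/2$, so the conditional expectation of $(4/3)^{a_j}$ is at most $2$. Hence
$$\Pr\Big[\sum_{j\in I_i}a_j>5\Lambda\Big]\le2^\Lambda(3/4)^{5\Lambda}\le2^{-\Lambda}.$$
Let $A$ be the ball of radius $2c\Delta_i$ around $v$. By (P2) and~\eqref{eq:R}, the probability that some $f_{j,a}$ with $j\ge i+\Lambda$ and $a\le5\Lambda$ is non-constant on $A$ is at most $40c^2\Lambda R^{-\Lambda}\le2^{-\Lambda}$.

With probability at least $1-2nL2^{-\Lambda}\ge3/4$, neither event occurs for any $v$ and $i$. Then all indices are at most $5\Lambda$. The set~\eqref{eq:window} is contained in $A$, so the maps chosen at levels $j\ge i+\Lambda$ are constant on it. It therefore equals the cell of level $i$ containing $v$.
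\end{proof}

Let $N_j(y)$ be the number of cells of level $j$ that meet $V(y)$. For a group in some $Y_i$, let $N(y)=N_i(y)$ for the least such $i$. Thus $N_j(y)\le N(y)$ for all $j\ge i$.

\begin{claim}\label{cl:split}
If $y\in Y_i$ for some $i\le j$, then $\E\big[N(y)\cdot\mathbf1[N_j(y)\ge2]\;\big|\;\xi\big]=O(\ell(y)/\Delta_j)$.
\end{claim}
\begin{proof}
If $y$ is simple then $N(y)=2$, and $N_j(y)\ge2$ has probability at most $\sum_{l\ge j}2c\,\ell(y)/\Delta_l$.

Let $y$ be compound, and let $i$ be least with $y\in Y_i$. By~\eqref{eq:small} and both parts of (P2), for $l\ge i$ the expectation of $N_l(y)$ given the higher levels is at most $N_{l+1}(y)\,(1+2c^2\ell(y)/\Delta_l)$. Also $\sum_{l\ge i}2c^2\ell(y)/\Delta_l\le16c^2\gamma\le1$. Since $N_L(y)=1$, we get $\E[N_j(y)-1]\le8c^2\ell(y)/\Delta_j$. Likewise, the expectation of $N_i(y)$ given the maps of levels $j$ and above is at most $3N_j(y)$. Now use $N_j\cdot\mathbf1[N_j\ge2]\le2(N_j-1)$.
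\end{proof}

\subsection{Choosing the portals}

For a cell $D$ of level $j$, let $S_D$ be a maximal subset of $V(T)\cap D$ with pairwise distances greater than $6\gamma\Delta_j$. Call $D$ {\em crowded} if $|S_D|\ge64cq/\gamma$. The {\em portals} of $D$ are private copies of the following vertices:
\begin{itemize}
\item the center of $D$;
\item the vertices of $S_D$, unless $D$ is crowded;
\item for each group in $\Pi(D)$ or pinned at $D$, its two ends if it is simple, and its depot otherwise.
\end{itemize}
Each cell has at most $b=1+64cq/\gamma+14b_0$ portals. We set $K=(\tau+2)b+2$.

Detours inside a crowded cell can be long, so we show that little load meets such cells. Let $\rho_j=16c\Delta_j$. A group is {\em $j$-borderline} if $\gamma\Delta_j<\sigma(y)\le\rho_j$. A group $y\in Y_j$ is {\em $j$-exposed} if $\ell(y)\le\rho_j$ and the $j$-borderline groups with depots within $\rho_j$ of $z(y)$ have total load at least $q\rho_j$. These notions depend on $\xi$ but on no other random choice.

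\begin{claim}\label{cl:crowded}
Every $y\in Y_j$ that meets a crowded cell $D$ of level $j$ is $j$-exposed.
\end{claim}
\begin{proof}
For $x\in S_D$, follow a path in $T$ from $x$ towards another vertex of $S_D$. Stop just after it first leaves the ball of radius $\gamma\Delta_j$ around $x$. Let $Y(x)$ be the set of groups $y_j(e)$ of the traversed edges $e$. Each of them meets the ball, and their total load is at least $\gamma\Delta_j$ by Lemma~\ref{lem:depots}(a). A simple group meets at most two of these balls. By~\eqref{eq:small}, a compound group meets at most one. So $\bigcup_xY(x)$ has total load at least $|S_D|\gamma\Delta_j/2\ge2q\rho_j$.

Every vertex in $D$ or in one of the balls has another vertex within distance $2c\Delta_j$. By~\eqref{eq:norm} and~\eqref{eq:small}, the group $y$ and all groups of $\bigcup_xY(x)$ have load at most $4c\Delta_j$. The depots of the latter groups are therefore within $(4c+2c+\gamma+4c)\Delta_j\le\rho_j$ of $z(y)$. Those with $\sigma>\rho_j$ have total load less than $q\rho_j$, by Lemma~\ref{lem:depots}(b). The others are $j$-borderline.
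\end{proof}

\begin{claim}\label{cl:exposed}
$\E\big[\sum_j\sum_{y\ j\text{-exposed}}\ell(y)\big]\le4\gamma\cdot\dense_q(T)$.
\end{claim}
\begin{proof}
Let $M_j$ be the total load of the $j$-borderline groups. A $j$-exposed group is either $j$-borderline or has $\ell(y)\le\rho_j<\sigma(y)$. Let $M'_j$ be the total load of the second kind. Sum $\ell(y)\ell(y')$ over all $y$ of the second kind and all $j$-borderline $y'$ with $d(z(y),z(y'))\le\rho_j$. This sum is at least $q\rho_jM'_j$ by definition, and at most $q\rho_jM_j$ by Lemma~\ref{lem:depots}(b). So the $j$-exposed groups have total load at most $2M_j$.

A given closed group is $j$-borderline only if $\Delta_j$ is one of $\log_2(16c/\gamma)$ powers of two. Each power of two occurs among the $\Delta_j$ with probability at most $1/r$. By~\eqref{eq:R} and Lemma~\ref{lem:depots}(c), $\E[\sum_jM_j]\le2\gamma\cdot\dense_q(T)$.
\end{proof}

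\subsection{Constructing $T'$}

A {\em link} joins two portals, and its length is the distance between their locations. We use links inside a cell, {\em vertical} links between a cell and its parent, and {\em lateral} links between siblings of a level $i$ whose clusters are adjacent in $Q_i$.

We replace each edge $e=uv$ of $T$ by a walk of links. Let $U$ be the lowest cell containing both $u$ and $v$, and let its level be $j+1$. We say that $e$ is {\em cut at level $j$}. For $0\le i\le j$, let $D_i$ be the cell of level $i$ containing $u$, and write $y_i=y_i(e)$. Choose a portal $p_i$ of $D_i$ by the first rule that applies.
\begin{enumerate}
\item[(R1)] If $y_j$ is $j$-stable and $y_i=y_j$, then $p_i$ is at $u$ if $y_j$ is simple, and at $z(y_j)$ otherwise.
\item[(R2)] If $i<j$, then $p_i$ is the center of $D_i$.
\item[(R3)] Otherwise $p_j$ is a portal of $D_j$ nearest to $V(y_j)\cap D_j$, with ties broken in a fixed order.
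\end{enumerate}
The portal in (R1) exists. Indeed, $y_j$ is pinned at $U$ and meets $D_i$. By~\eqref{eq:norm} and~\eqref{eq:small} it belongs to $\Pi(D_i)$, except possibly when it is simple and $D_i=\{u\}$. In that case $S_{D_i}=\{u\}$ supplies the portal. Note that $p_0$ is at $u$ under every rule.

For $i<j$ we go from $p_i$ to $p_{i+1}$ as follows. If $y_i=y_{i+1}$, take one vertical link. Otherwise $p_i$ is the center of $D_i$, and we make a {\em transfer} to the next depot. Let $P\in\cP_i$ contain $z(y_{i+1})$. Follow a fixed path from (P4) through centers of children of $D_{i+1}$, from $D_i$ to the child indexed by $P$. Then take a vertical link to $p_{i+1}$.

Do the same from $v$, reaching a portal $p'_j$. If $y_j$ is $j$-stable, join $p_j$ to $p'_j$ through the portals of $U$ at the same locations. This costs $d(e)$ if $y_j$ is simple, and nothing otherwise. If $y_j$ is not $j$-stable, join $p_j$ to $p'_j$ by one {\em crossing} link, which is lateral by (P3).

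Take the union of these walks as a multigraph, and remove copies of each link in pairs until one or two remain. Finally, replace each lateral link of level $i$ whose edge of $Q_i$ is missing from $Q'_i$ by two vertical links through the center of the parent cell. The result, on the portals that are used, is $T'$. It is connected. The portal at $v$ of the level-$0$ cell $\{v\}$ has the same degree parity as $v$ has in $T$, and all other portals have even degree.

We can now prove the key lemma.

\begin{lemma}\label{lem:cost}
There is a random variable $X\ge0$ with $d(T')\le d(T)+X$ and $\E[X]=O(\gamma)\cdot\dense_q(T)$.
\end{lemma}
\begin{proof}
Both ends of a lateral link of level $i$ lie within $O(\Delta_{i+1})$ of the parent's center. Since $Q'_i$ is independent of the cells, the final replacement costs $O(\eta\Delta_{i+1})=O(\gamma\Delta_i)$ per link in expectation. Accordingly, define the {\em price} of a link before this replacement as its length, plus $\gamma\Delta_i$ if it is lateral of level $i$.

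If $e$ is cut at level $j$ and $y_j(e)$ is simple, then the term $d(T)$ pays for up to $d(e)$ of the length between $p_j$ and $p'_j$. We charge all remaining price to pairs $(y,j)$, where $y$ is one of $y_0(e),\ldots,y_j(e)$. At most two copies of a link survive, so up to a factor of two it suffices to count distinct links. A pair $(y,j)$ is charged only if $N_j(y)\ge2$. By Claim~\ref{cl:split}, if its charge is at most $O(N(y)\cdot w)$ for some $w$ determined by $y$, $j$ and $\xi$, then its expected charge given $\xi$ is
\begin{equation}\label{eq:flow}
O\big(\ell(y)\cdot w/\Delta_j\big).
\end{equation}
This is the median term from the introduction: demand times distance, divided by capacity. There are three kinds of charge.

\medskip\noindent{\em Transfers.} Charge the lateral path of a transfer at level $i$ to $(y,j)$ with $y=y_i$. By~\eqref{eq:small} its ends are within $c\Delta_i+4\gamma\Delta_{i+1}+\Delta_i$ of each other, so by (P4) its price is $O(\gamma\Delta_{i+1})$. If $p_{i+1}$ is given by (R1), include the vertical link that follows, which has length at most $\Delta_i$. All other vertical links into portals given by (R1) have length zero.

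The level $i$ is determined by $y$, since $\gamma\Delta_i<\sigma(y)\le\gamma\Delta_{i+1}$. The path is determined by $y$ and $D_i$, so there are at most $N(y)$ such paths. We apply~\eqref{eq:flow} with $w=\gamma\Delta_{i+1}$. The sum over $j\ge i+1$ is $O(\gamma\ell(y))$.

\medskip\noindent{\em Links into centers.} Charge a v
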